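\documentclass[a4paper,11pt]{article}

\usepackage[top=3cm,bottom=3cm,left=2.5cm,right=2.5cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{leftmargin=2.2em,itemsep=0.15em,topsep=0.25em}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}

\title{A phase transition in the number of cliques in critical graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An $n$-vertex $k$-critical graph has at most $n$ cliques of size $k-1$, but Stiebitz (1987) showed that it can have $\Omega(n^r)$ cliques of size $r$ whenever $2\le r\le k-2$. We study the leading constant for all these $r$ and all large $k$, and show that it undergoes a phase transition at $r\approx 0.5828k$. Below this threshold, the maximum number of $r$-cliques is asymptotic to the number in the Tur\'an graph with $k-4$ parts. Above it, the maximum is larger and has the form $\binom{k-2}{r}\bigl(n/(k-1+\xi)\bigr)^r$ for large $n$, where $\xi\to0$ as $k\to\infty$. In particular, the maximum number of $(k-2)$-cliques is a proportion $1/e+o_k(1)$ of the number in the Tur\'an graph with $k-2$ parts.
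\end{abstract}

\section{Introduction}\label{sec:intro}

All graphs in this paper are finite and simple. Call a graph \emph{$k$-critical} if it cannot be properly colored with $k-1$ colors although each of its proper subgraphs can. We denote by $t_r(G)$ the number of $r$-cliques of $G$, and by $g_{k,r}(n)$ the largest value of $t_r(G)$ over all $k$-critical graphs $G$ of order $n$.

The largest cliques are well understood. Gallai conjectured that $g_{k,k-1}(n)\le n$. This was confirmed by Stiebitz~\cite{Stiebitz} for $k=4$ and by Abbott and Zhou~\cite{AZ} in general. Gao and Ma~\cite{GM} lowered the bound to $n-k+3$ for $n>k\ge4$, and Wang~\cite{Wang} recently identified the graphs that attain it.

Smaller cliques can be far more numerous: Stiebitz~\cite{Stiebitz} constructed arbitrarily large $k$-critical graphs with $\Omega(n^r)$ cliques of each size $r$ between $2$ and $k-2$. The case $r=2$ is the old problem of Erd\H{o}s on the maximum number of edges of a critical graph; see~\cite[Section~5.1]{JT}. Dirac~\cite{Dirac} and Toft~\cite{Toft} gave the classical constructions, which have $(\frac12-\frac{3}{2k}+o(1))n^2$ edges when $k\ge6$ is divisible by $3$. Luo, Ma, and Yang~\cite{LMY} proved an upper bound of $(\frac12-\frac1{2(k-2)}-c_k)n^2$ with $c_k\ge1/(36(k-1)^2)$. For general $r$, put
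\[
  \lambda_p(r)=\binom pr p^{-r},
\]
so that the balanced complete $p$-partite graph, the \emph{Tur\'an graph}, has $(\lambda_p(r)+o(1))n^r$ cliques of size $r$. The theorem of Abbott and Zhou, combined with Zykov's theorem~\cite{Zykov}, gives $g_{k,r}(n)\le(\lambda_{k-2}(r)+o(1))n^r$. Thus the order of magnitude is known, and what remains is the constant.

\begin{problem}\label{prob}
Determine the asymptotic behavior of $g_{k,r}(n)/n^r$ for $2\le r\le k-2$.
\end{problem}

Our main result treats Problem~\ref{prob} for large $k$. Let $\rho_0=0.5828\ldots$ be the unique solution in $(0,1)$ of $(1-\rho)^2e^{3\rho}=1$. Unless stated otherwise, $o(1)$ refers to $n\to\infty$ with $k$ and $r$ fixed.

\begin{theorem}\label{thm:phase}
For every $\eps>0$ there is $k_0$ such that the following hold for all $k\ge k_0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $2\le r\le(\rho_0-\eps)k$, then
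\[
  g_{k,r}(n)=(1+o(1))\binom{k-4}{r}\Bigl(\frac n{k-4}\Bigr)^r .
\]
\item If $(\rho_0+\eps)k\le r\le k-2$, then the formula in \textup{(i)} is false, and for all large $n$,
\[
  \binom{k-2}{r}\Bigl(\frac n{k-1+\eps}\Bigr)^r\le g_{k,r}(n)\le\binom{k-2}{r}\Bigl(\frac n{k-1-\eps}\Bigr)^r .
\]
\end{enumerate}
\end{theorem}

The case $r=2$ gives $(1-\frac1{k-4}+o(1))n^2/2$ for the maximum number of edges when $k$ is large. At the other end, the lower and upper limits of $g_{k,k-2}(n)/(n/(k-2))^{k-2}$ as $n\to\infty$ both tend to $1/e$ as $k\to\infty$.

Theorem~\ref{thm:phase} follows from a pair of bounds that hold for every $r$, including the values close to $\rho_0k$.

\begin{theorem}\label{thm:bounds}
Let $q=k-2$ and $2\le r\le q$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $k\ge7$, then
$g_{k,r}(n)\ge\bigl(\max\{\lambda_{q-2}(r),\,(1-1/q)^r\lambda_q(r)\}-o(1)\bigr)n^r$.
\item If $0<\eps\le1/2$ and $k$ is sufficiently large in terms of $\eps$ alone, then
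\[
  g_{k,r}(n)\le\bigl(\max\{\lambda_{q-2}(r),\,e^{-(1-\eps)r/q}\lambda_q(r)\}+o(1)\bigr)n^r .
\]
\end{enumerate}
\end{theorem}

The two terms come from competing constructions. A complete $(k-4)$-partite graph can be extended to a $k$-critical graph by adding $o(n)$ vertices. Nearly all of a complete $(k-2)$-partite graph can also be kept, but the additional vertices then amount to about one further part. The two extra parts are worth this price only for large cliques.

These results do not settle Problem~\ref{prob} completely. In the range (ii) the constant is determined only up to a factor that tends to $1$ as $k\to\infty$. We do not compute $k_0$, and our upper bound says nothing about small $k$, such as the question whether $g_{6,2}(n)\sim n^2/4$.

To prove Theorem~\ref{thm:bounds}(b), we show that a graph with too many $r$-cliques contains a $(k-3)$-clique whose vertices have nearly disjoint non-neighborhoods. This clique almost determines the colorings of all edge deletions. A dimension count and a recoloring argument then force about $n/k$ vertices of small degree.

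\section{Preliminaries}\label{sec:prelim}

Throughout, $q=k-2$ and $x_+=\max\{x,0\}$. We use the following known results.

\begin{lemma}[Abbott and Zhou~\cite{AZ}]\label{lem:AZ}
For $k\ge4$, a $k$-critical graph of order $n$ has at most $n$ cliques of size $k-1$.
\end{lemma}

\begin{lemma}[Fisher and Ryan~\cite{FR}]\label{lem:FR}
If $H$ is a $K_{p+1}$-free graph of order $h$, then $\bigl(t_j(H)/\binom pj\bigr)^{1/j}$ is nonincreasing for $1\le j\le p$. In particular, Zykov's bound $t_j(H)\le\lambda_p(j)h^j$ holds.
\end{lemma}

The lemma is often stated with $p$ equal to the clique number $\omega$. It follows for larger $p$ because $(\binom\omega j/\binom pj)^{1/j}$ is nonincreasing in $j$. We also use the Caro--Wei bound (see~\cite{AS}), applied to the complement: if $H$ is $K_{q+1}$-free of order $h$, then $\sum_v1/(h-d_H(v))\le q$.

We record some elementary facts about $\lambda_p$. Directly from the definition,
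\begin{equation}\label{eq:link}
  r\lambda_p(r)=\lambda_{p-1}(r-1)(1-1/p)^{r-1}.
\end{equation}
For $j\le p\le q$ we have $\lambda_p(j)/\lambda_q(j)=\prod_{i<j}\bigl(1-\frac{i(q-p)}{p(q-i)}\bigr)$. If $q$ is large, $q-3\le p\le q$, and $j\le3q/4$, this product is at least $e^{-7j^2/q^2}$. Hence, for such $p$ and $q$,
\begin{equation}\label{eq:close}
  \lambda_p(j)\ge(1-7j^2/q^2)\lambda_q(j)\quad(j\le q),\qquad
  \lambda_q(j)\le55\lambda_p(j)\quad(j\le3q/4).
\end{equation}
Let $\Psi(\rho)=2+2\rho^{-1}\log(1-\rho)$. This function decreases strictly on $(0,1)$, and $\Psi(\rho_0)=-1$. For $\rho=r/q\le3/4$,
\begin{equation}\label{eq:ratio}
  \frac{\lambda_{q-2}(r)}{\lambda_q(r)}=\frac{(q-r)(q-r-1)}{q(q-1)}\Bigl(1-\frac2q\Bigr)^{-r}
  =\exp\bigl(\rho\,(\Psi(\rho)+O(1/q))\bigr),
\end{equation}
with an absolute implied constant. The ratio is nonincreasing in $r$, and $e^{3/2}/16<0.29$. So for large $q$,
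\begin{equation}\label{eq:top}
  \lambda_{q-2}(r)\le0.3\,\lambda_q(r)\qquad(r>3q/4).
\end{equation}

In the next three lemmas, $G$ is a $k$-critical graph with more than $k$ vertices, and the colors are $0,1,\dots,q$. For each edge $xy$, the graph $G-xy$ has a coloring, and $x$ and $y$ share a color in it, which we always take to be $0$. Each of $x$ and $y$ has a neighbor of every nonzero color, since otherwise we could recolor it and obtain a coloring of $G$. Given a clique $K=\{v_1,\dots,v_m\}$, define
\[
  M(u)=\{i: uv_i\notin E(G)\},\qquad s(u)=|M(u)|,\qquad U_i=\{u\notin K: M(u)=\{i\}\}.
\]
Note that $M(v_i)=\{i\}$. If $xy$ is an edge between $U_i$ and $U_j$ with $i\ne j$, then every vertex of $K$ is adjacent to $x$ or $y$. We may therefore normalize a coloring of $G-xy$ so that each $v_l$ has color $l$.

Fixing a clique in order to restrict the colorings of edge deletions is the idea behind the key lemma of Luo, Ma, and Yang~\cite{LMY}. Our first lemma combines it with summation over color classes, as in the linear-algebra proofs in~\cite{Stiebitz,AZ,GM,Wang}. Here the weights are placed on edges, like the stresses of bipartite rigidity theory~\cite{KNN}.

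\begin{lemma}\label{lem:stress}
Let $K$ be a $(q-1)$-clique, let $i\ne j$, and let $X\subseteq U_i$ and $Y\subseteq U_j$. Let $Z_X$ be the set of vertices $z$ that satisfy $i\in M(z)$ and have a neighbor in $X$. Define $Z_Y$ in the same way from $j$ and $Y$. Then $X\times Y$ contains at least $(|X|-|Z_X|)_+(|Y|-|Z_Y|)_+$ nonadjacent pairs.
\end{lemma}

\begin{proof}
Let $L_X\subseteq\QQ^X$ consist of the vectors whose coordinates sum to zero over $N(z)\cap X$ for every $z\in Z_X$, and define $L_Y$ similarly. The space $L_X\otimes L_Y$ of functions on $X\times Y$ has dimension at least $(|X|-|Z_X|)_+(|Y|-|Z_Y|)_+$. If the lemma fails, this space contains a nonzero function $\omega$ that vanishes on all nonadjacent pairs. Choose an edge $xy$ with $\omega(x,y)\ne0$, and take a normalized coloring of $G-xy$.

Let $z$ be a neighbor of $x$ of color $i$, and let $z'$ be a neighbor of $y$ of color $j$. Then $z\in Z_X$ and $z'\in Z_Y$. Every vertex of $N(z)\cap X$ has neighbors of all the colors $1,\dots,q-1$, so this set splits into color classes $X_0$ and $X_q$. Likewise $N(z')\cap Y=Y_0\cup Y_q$. Write $\omega(A,B)$ for the sum of $\omega$ over $A\times B$. The definitions of $L_Y$ and $L_X$ give
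\[
  \omega(X_0,Y_0)+\omega(X_0,Y_q)=0,\qquad \omega(X_0,Y_q)+\omega(X_q,Y_q)=0 .
\]
Hence $\omega(X_0,Y_0)=\omega(X_q,Y_q)$. But $xy$ is the only monochromatic edge, so the left side equals $\omega(x,y)\ne0$ and the right side equals $0$.
\end{proof}

With one more vertex in the clique, a recoloring argument applies.

\begin{lemma}\label{lem:recolor}
Let $K$ be a $q$-clique, let $y\in U_q$, and let $X=N(y)\cap(U_1\cup\dots\cup U_{q-1})$. If $|X|\ge3$, then
\[
  |X|\le\sum_{u:\,s(u)\ge2}(s(u)+1).
\]
\end{lemma}

\begin{proof}
For each $x\in X$, fix a normalized coloring $\phi_x$ of $G-xy$. Then $\phi_x(u)\in\{0\}\cup M(u)$ for every vertex $u$. Let
\[
  A_x=\{u:\phi_{x'}(u)\ne\phi_x(u)\text{ for all }x'\in X\setminus\{x\}\}.
\]
We have $x\in A_x$ and $y\notin A_x$. It suffices to find, for each $x$, a vertex $u\in A_x$ with $s(u)\ge2$, because the resulting pairs $(u,\phi_x(u))$ are distinct.

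Suppose that $s(u)\le1$ for all $u\in A_x$. Each vertex of $A_x$ then has only two possible colors, so all the colorings $\phi_{x'}$ with $x'\ne x$ agree on $A_x$. Let $\psi$ equal these colorings on $A_x$ and equal $\phi_x$ elsewhere. It is proper on $A_x$ because $y\notin A_x$, and proper on the complement because $x\in A_x$.

Consider an edge $uv$ with $u\in A_x$ and $v\notin A_x$. Choose $x'\ne x$ with $\phi_{x'}(v)=\phi_x(v)$. If $v=y$, then every $x'$ has this property, and we choose $x'\notin\{x,u\}$. In either case $uv\ne x'y$, and $\psi$ agrees with $\phi_{x'}$ on $u$ and $v$. Thus $\psi$ is a proper $(k-1)$-coloring of $G$, a contradiction.
\end{proof}

Together, these lemmas show that a dense part of $G$ containing a suitable clique must omit many vertices.

\begin{lemma}\label{lem:omit}
Let $0<\gamma\le1/200$, and let $S\subseteq V(G)$ have size $h\ge q/\gamma$. Put $\bar d(v)=|S\setminus N(v)|$. Suppose that $\bar d(v)\le\gamma h$ for all $v\in S$, and that $S$ contains a $(q-1)$-clique $K$ with $\sum_{v\in K}\bar d(v)\le(1+2\gamma)h$. Then
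\[
  |V(G)\setminus S|\ge(1-2\sqrt\gamma)\,\frac h{q+1}.
\]
\end{lemma}

\begin{proof}
Write $w=|V(G)\setminus S|$. For any clique, the sum of $\bar d$ over its vertices equals $\sum_{u\in S}s(u)$, where $s$ is defined from that clique.

\textbf{A larger clique exists.}
Suppose first that $S$ contains a $q$-clique $K'$ with $\sum_{v\in K'}\bar d(v)\le(1+4\gamma)h$, and define $s$ and $U_i$ from $K'$. Since $G$ contains no $K_k$, the vertices with $s(u)=0$ form an independent set, so at most $\gamma h$ of them lie in $S$. Hence
\[
  \sum_{u\in S:\,s(u)\ge2}(s(u)-1)\le5\gamma h .
\]
It follows that the sets $U_i$ cover at least $h-6\gamma h-q\ge(1-7\gamma)h$ vertices of $S$. After relabeling, choose $y\in U_q\cap S$. Both $|U_q\cap S|$ and $\bar d(y)$ are at most $\gamma h$, so the set $X$ of Lemma~\ref{lem:recolor} has at least $(1-9\gamma)h$ elements. As $s+1\le3(s-1)$ for $s\ge2$, that lemma gives
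\[
  (1-9\gamma)h\le15\gamma h+(q+1)w .
\]
This is enough, since $24\gamma\le2\sqrt\gamma$.

\textbf{No such clique exists.}
Now define $M$, $s$, and $U_i$ from $K$, and put $X_i=U_i\cap S$. No vertex of $S$ has $s(u)=0$, since it could be added to $K$ to form a clique $K'$ as above. Similarly, each $X_i$ is independent, since the ends of an edge in $X_i$ could replace $v_i$. Therefore
\[
  \sum_{u\in S:\,s(u)\ge2}(s(u)-1)\le2\gamma h,\qquad \sum_i|X_i|\ge h-2\gamma h-q\ge(1-3\gamma)h .
\]
Let $Z_i$ be the set $Z_{X_i}$ of Lemma~\ref{lem:stress}. A vertex $z\in Z_i\cap S$ has $i\in M(z)$ and does not belong to the independent set $X_i\cup\{v_i\}$, so $s(z)\ge2$. Thus $\sum_i|Z_i\cap S|\le4\gamma h$. The numbers $b_i=(|X_i|-|Z_i|)_+$ consequently satisfy
\[
  \sum_ib_i\ge(1-7\gamma)h-(q-1)w .
\]
Lemma~\ref{lem:stress} gives $\sum_{i\ne j}b_ib_j\le\sum_{v\in S}\bar d(v)\le\gamma h^2$. Also $b_i\le\bar d(v_i)\le\gamma h$, so $\sum_ib_i^2\le\gamma h^2$. Hence $\sum_ib_i\le\sqrt{2\gamma}\,h$, and the result follows from $7\gamma+\sqrt{2\gamma}\le2\sqrt\gamma$.
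\end{proof}

Our constructions use list colorings, with lists contained in $\{0,\dots,q\}$. A vertex with no specified list may take any color. A \emph{switch} is a vertex whose list has two colors, one called \emph{on} and the other \emph{off}; we regard it as a Boolean variable. The next lemma uses a routine clause gadget. The underlying principle, that a few vertices can single out one member of a large independent set, is familiar from the work of Simonovits~\cite{Simonovits} and Lov\'asz~\cite{Lovasz}.

\begin{lemma}\label{lem:grid}
Let $q\ge5$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Given a clause of length $\ell$ on some switches, one can add $O(\ell)$ vertices with lists so that a coloring of the switches extends to the new vertices exactly when it satisfies the clause.
\item Let $\Gamma$ be an $m\times m$ array of independent vertices, let $a$ be a color, and let $B$ be a set of one or two other colors. One can add $O_q(m)$ vertices with lists, including a switch $w(\Gamma,c)$ for each color $c\notin\{a\}\cup B$, so that the following hold.
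\begin{itemize}
\item In any coloring with $w(\Gamma,c)$ on, some vertex of $\Gamma$ has color $c$.
\item There is a coloring in which all of $\Gamma$ has color $a$.
\item For all $z\in\Gamma$, $b\in B$, and $c\notin\{a\}\cup B$, there is a coloring with $w(\Gamma,c)$ on in which $z$ has color $c$ and every other vertex of $\Gamma$ has color $a$ or $b$.
\end{itemize}
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By repeating literals, assume that $\ell\ge3$ is odd. Take a cycle $p_1\dots p_\ell$ with all lists equal to $\{0,1,2\}$. Suppose that the $i$th literal concerns a switch $u$ with list $\{c,c'\}$ and is false when $u$ has color $c$. Choose $d\notin\{0,1,2,c,c'\}$, and add a path $uu'u''p_i$ in which $u'$ and $u''$ have lists $\{c,d\}$ and $\{d,0\}$. If the literal is false, then $u''$ is forced to have color $0$. If it is true, we may give $u'$ color $c$ and $u''$ color $d$, which leaves $p_i$ unrestricted. So the odd cycle can be colored exactly when some literal is true.

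(ii) For each column, add a switch with on-color $a$, adjacent to all vertices of that column. For each row and each color $c'\ne a$, add a switch with on-color $c'$, adjacent to all vertices of that row. Choose all their off-colors outside $\{a\}\cup B$. Using (i), impose the following condition for each $c\notin\{a\}\cup B$: if $w(\Gamma,c)$ is on, then some column switch is on, and in some row all switches with on-color different from $c$ are on. With one auxiliary switch for each row and each $c$, these conditions are expressed by clauses of total length $O_q(m)$.

If $w(\Gamma,c)$ is on, the vertex lying in both the chosen row and the chosen column can only have color $c$. For the second property, turn every switch off. For the third, turn on $w(\Gamma,c)$, the switch of the column of $z$, the switches of its row with on-color different from $c$, and the corresponding auxiliary switch. Leave all other switches off. Give $z$ color $c$, the rest of its column color $b$, and the rest of $\Gamma$ color $a$. This coloring is proper.
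\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:bounds}\textup{(a)}]
Suppose that a graph $J$ cannot be colored from its lists, but that $J-e$ can be for every edge $e$ in some set $E^*$. Add a clique with one vertex for each color, and join each vertex of $J$ to the colors missing from its list. The resulting graph is not $(k-1)$-colorable, so it has a $k$-critical subgraph. This subgraph contains $E^*$.

We may also increase its order to any $n\ge|V(J)|+2k$ at the cost of one edge. Indeed, $k$-critical graphs exist for every order at least $k+2$, and the Haj\'os sum of two $k$-critical graphs is $k$-critical (see~\cite{JT}). It therefore suffices to construct suitable graphs $J$ of order $Cm^3+O(m^2)$ for all $m$, where $C$ depends only on $k$. Every array below is an $m\times m$ array equipped as in Lemma~\ref{lem:grid}(ii).

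Both constructions contain a complete multipartite graph with parts $V_1,\dots,V_p$, and sets of switches $W_1,\dots,W_p$. Turning on a switch of $W_i$ will force some vertex of $V_i$ to have color $0$. For each $i$, we impose the clause that some switch in $\bigcup_{j\ne i}W_j$ is on. These clauses hold exactly when two different sets $W_i$ each contain a switch that is on. Hence $J$ has no coloring.

\textbf{A construction with $q-2$ parts.}
Let $p=q-2$, and let $V_i$ be the union of $m$ arrays with $a=i$ and $B=\{q-1,q\}$. Let $W_i$ consist of the switches $w(\Gamma,0)$ of these arrays. Consider an edge $xy$ between two parts. Color the array of $x$ so that $x$ has color $0$, using $b=q-1$, and color the array of $y$ so that $y$ has color $0$, using $b=q$. Give every other array its color $a$. This extends to a coloring of $J-xy$.

Thus $E^*$ may be taken to contain all edges between the parts. Since $J$ has $(q-2)m^3+O(m^2)$ vertices, we obtain $g_{k,r}(n)\ge(\lambda_{q-2}(r)-o(1))n^r$.

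\textbf{A construction with $q$ parts.}
Let $p=q$. For each $j\in\{1,\dots,q\}$, take $m$ arrays with $a=j$ and $B=\{0\}$. For each vertex $z$ of such an array and each $i\in\{1,\dots,q\}\setminus\{j\}$, add a new neighbor of $z$ with list $\{0,i\}$, and place it in $V_i$. These neighbors play the role of the matchings in Toft's graph~\cite{Toft}. Let $W_i$ consist of the switches $w(\Gamma,i)$ of all arrays with $a\ne i$. If one of them is on, then some array vertex has color $i$, and its neighbor in $V_i$ has color $0$, as required.

Let $x\in V_i$ and $y\in V_{i'}$, where $i\ne i'$, be attached to vertices $z$ and $z'$ of different arrays. Color these two arrays so that $z$ has color $i$ and $z'$ has color $i'$, using $b=0$. Give every other array its color $a$. Finally, give $x$ and $y$ color $0$, and give all remaining vertices of each $V_l$ color $l$. This extends to a coloring of $J-xy$.

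Thus $E^*$ may be taken to contain all but $O(m^5)$ of the edges between the parts. Each part has $(q-1)m^3$ vertices, and $J$ has $q^2m^3+O(m^2)$ vertices. Hence
\[
  g_{k,r}(n)\ge\Bigl(\binom qr\Bigl(\frac{q-1}{q^2}\Bigr)^r-o(1)\Bigr)n^r=\bigl((1-1/q)^r\lambda_q(r)-o(1)\bigr)n^r.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bounds}\textup{(b)}]
Put $\gamma=(\eps/8)^2$, and choose constants with
\[
  1/q\ll\tau\ll\beta\ll\delta\ll\gamma,
\]
meaning that each is sufficiently small in terms of those to its right. None of them depends on $r$. Write
\[
  \rho=r/q,\qquad \lambda_p=\lambda_p(r),\qquad \Lambda=\max\{\lambda_{q-2},\,e^{-(1-\eps)\rho}\lambda_q\}.
\]
Then $\Lambda/\lambda_q\ge e^{-\rho}$, and $\Lambda/\lambda_q\ge1-7\rho^2$ by~\eqref{eq:close}.

Fix $\eta>0$, and suppose that $G$ is a $k$-critical graph of large order $n$ with $t_r(G)\ge(\Lambda+2\eta)n^r$. By Lemma~\ref{lem:AZ}, deleting at most $n$ edges leaves a $K_{q+1}$-free graph $G_0$, and $t_r(G_0)\ge(\Lambda+\eta)n^r$. We find a set $S$ that contradicts Lemma~\ref{lem:omit}. In what follows, a vertex counts as one of its own non-neighbors.

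\textbf{Removing vertices of small degree.}
Starting from $G_0$, repeatedly delete a vertex with more than $\tau m$ non-neighbors, where $m$ is the current order. Stop when there is no such vertex, or when at least $(1-\eps/2)n/q$ vertices have been deleted. Let $H$ be the remaining graph, with vertex set $S$ and order $h$.

Neighborhoods are $K_q$-free. By Lemma~\ref{lem:FR} and~\eqref{eq:link}, each deletion therefore destroys at most
\[
  \lambda_{q-1}(r-1)\bigl((1-\tau)m\bigr)^{r-1}\le\sigma r\lambda_qm^{r-1}
\]
cliques of size $r$, where $\sigma=(1-\tau/2)^{r-1}$. Summing over $m$, we get for large $n$
\begin{equation}\label{eq:peel}
  t_r(H)\ge(\Lambda+\eta/2)n^r-\sigma\lambda_q(n^r-h^r).
\end{equation}
Since $t_r(H)\le\lambda_qh^r$, the number $x=1-(h/n)^r$ satisfies $(1-\sigma)x\le1-\Lambda/\lambda_q$.

Suppose that at least $(1-\eps/2)n/q$ vertices were deleted. Then $x\ge x_0:=1-e^{-(1-\eps/2)\rho}$, and $\rho/4\le x_0\le\rho$. If $r\ge\tau^{-2}$, then $\sigma<\eps/6$, and
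\[
  (1-\sigma)x\ge x_0-\sigma\rho>x_0-\frac{\eps\rho}{2e}\ge1-e^{-(1-\eps)\rho}\ge1-\Lambda/\lambda_q .
\]
If $r<\tau^{-2}$, then $\rho<1/(\tau^2q)$, and
\[
  (1-\sigma)x\ge\tau\rho/8>7\rho^2\ge1-\Lambda/\lambda_q .
\]
Both cases are impossible. Hence
\begin{equation}\label{eq:few}
  n-h<(1-\eps/2)n/q,
\end{equation}
and $a(v):=1-d_H(v)/h\le\tau$ for every $v\in S$.

Moreover, $\sigma\lambda_q\le\Lambda$. Indeed, $\sigma<1/e$ when $r\ge\tau^{-2}$, and $\sigma\le1-\tau/2\le1-7\rho^2$ otherwise. So~\eqref{eq:peel} gives
\begin{equation}\label{eq:dense}
  t_r(H)\ge(\Lambda+\eta/2)h^r .
\end{equation}

\textbf{The remaining graph is nearly regular.}
Let $\EE$ denote the average over $S$, and put $\pi(v)=(a(v)-1/q)_+$. We show that
\begin{equation}\label{eq:mean}
  \EE\pi\le\beta/q .
\end{equation}
Let $\ell=\lceil10/\beta^2\rceil$ and $j=\min\{r,\ell\}$. By Lemma~\ref{lem:FR} and~\eqref{eq:dense},
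\[
  \frac{t_j(H)}{\lambda_q(j)h^j}\ge\Bigl(\frac\Lambda{\lambda_q}\Bigr)^{j/r}\ge1-\frac{\beta^2}{4q}\binom j2 .
\]
The last step uses $\Lambda/\lambda_q\ge e^{-\rho}$ if $r>\ell$, and $\Lambda/\lambda_q\ge1-7\rho^2$ if $r\le\ell$.

Choose $j$ vertices of $H$ independently and uniformly. Since $j!\lambda_q(j)\ge1-\binom j2/q$, they are pairwise adjacent with probability at least $1-\binom j2(1+\beta^2/4)/q$. On the other hand, a given pair is nonadjacent with probability $\EE a$, and two given distinct pairs are both nonadjacent with probability at most $\tau\EE a$. By the Bonferroni inequality, the same probability is at most $1-\binom j2(1-\ell^2\tau)\EE a$. Thus $\EE(qa)\le1+\beta^2/2$.

The Caro--Wei bound gives $\EE(1/(qa))\le1$, so $\EE\bigl((qa-1)^2/(qa)\bigr)\le\beta^2/2$. By the Cauchy--Schwarz inequality, $\EE|qa-1|\le\beta$. This proves~\eqref{eq:mean}.

\textbf{A weighted form of Zykov's bound.}
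Call a clique of $H$ \emph{light} if the sum of $\pi$ over its vertices is at most $\gamma$. Let $p\in\{q-3,q-2\}$ and $1\le j\le r$. We claim that if $T\subseteq S$ has at least $h/2$ vertices and contains no light $(p+1)$-clique, then
\begin{equation}\label{eq:claim}
  t_j(H[T])\le(\lambda_p(j)+\delta\theta)|T|^j,\qquad\text{where }\theta=(j/q)^2\lambda_q(j).
\end{equation}

We use the method of Motzkin and Straus~\cite{MS}, with a linear penalty. Suppose that~\eqref{eq:claim} fails; then $j\ge2$. For a probability vector $\mu$ on $T$, let
\[
  P(\mu)=\sum_Q\prod_{v\in Q}\mu_v,\qquad F(\mu)=P(\mu)-\kappa\sum_{v\in T}\mu_v\pi(v),\qquad \kappa=\frac{14q\theta}\gamma,
\]
where $Q$ ranges over the $j$-cliques in $T$. By~\eqref{eq:mean}, the penalty at the uniform vector is at most $2\kappa\beta/q\le\delta\theta/2$. Choose a maximizer $\mu$ of $F$ with minimal support $K$, and write $P=P(\mu)$. Then
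\begin{equation}\label{eq:value}
  P\ge F(\mu)>\lambda_p(j)+\delta\theta/2\ge\delta\lambda_q(j)/4 .
\end{equation}
The last inequality follows from~\eqref{eq:close} if $j\le3q/4$, and from the definition of $\theta$ otherwise.

The function $F$ is affine along any transfer of weight between two nonadjacent vertices, so $K$ is a clique. Maclaurin's inequality gives $P\le\lambda_{|K|}(j)$. Hence $\max\{j,p+1\}\le|K|\le q$, and in particular $K$ is not light.

We next show that all weights on $K$ are at least $1/(2q)$. Let $D_v=\partial P/\partial\mu_v$. By maximality, $D_v-\kappa\pi(v)$ is constant on $K$. Therefore, using~\eqref{eq:value} and $\tau\ll\delta$, we have for all $u,v\in K$
\begin{equation}\label{eq:derivative}
  |D_u-D_v|\le\kappa\tau\le\frac{56\tau}{\gamma\delta}\cdot\frac{j^2P}q\le\frac{j^2P}{16q}.
\end{equation}
As $\sum_v\mu_vD_v=jP$, it follows that $D_v\ge jP/2$ for all $v\in K$.

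Choose distinct $u,v\in K$ of least and greatest weight, respectively. Let $E_i$ be the $i$th elementary symmetric function of the other weights. Then
\[
  D_v=E_{j-1}+\mu_uE_{j-2},\qquad D_u=E_{j-1}+\mu_vE_{j-2}.
\]
Since $E_{j-1}\le E_{j-2}/(j-1)$ and $\mu_u\le1/j$, we get $E_{j-2}\ge(j-1)D_v/2\ge j^2P/8$. Now~\eqref{eq:derivative} gives $\mu_v-\mu_u\le1/(2q)$. As $\mu_v\ge1/q$, we have $\mu_u\ge1/(2q)$.

Because $K$ is not light, the penalty at $\mu$ exceeds $\kappa\gamma/(2q)=7\theta$. By~\eqref{eq:close}, $F(\mu)<\lambda_q(j)-7\theta\le\lambda_p(j)$. This contradicts~\eqref{eq:value} and proves~\eqref{eq:claim}.

\textbf{Finding the clique.}
We show that $H$ has a $(q-1)$-clique $K$ with $\sum_{v\in K}\pi(v)\le2\gamma$. Suppose not. Then $H$ has no light $(q-1)$-clique. Since $\pi\le\tau\le\gamma$, no neighborhood in $H$ contains a light $(q-2)$-clique.

If $r>3q/4$, then~\eqref{eq:claim} and~\eqref{eq:top} give
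\[
  t_r(H)\le(0.3+\delta)\lambda_qh^r<e^{-1}\lambda_qh^r\le\Lambda h^r,
\]
contrary to~\eqref{eq:dense}. So assume that $r\le3q/4$. By~\eqref{eq:close}, the bound in~\eqref{eq:claim} is then at most $(1+55\delta\rho^2)\lambda_p(j)|T|^j$.

Let $X=\{v\in S:\pi(v)>\gamma/q\}$. Delete $\min\{|X|,\lfloor\gamma h/(2q)\rfloor\}$ vertices of $X$, one at a time, to obtain a graph $H'$ of order $h'$. When a vertex is deleted from a graph of current order $m$, it has at least $h/2$ neighbors and at least $(1+\gamma/2)m/q$ non-neighbors. Apply~\eqref{eq:claim} to its neighborhood with $p=q-3$ and $j=r-1$, and use~\eqref{eq:link}. The number of $r$-cliques destroyed is at most
\begin{align*}
  (1+55\delta\rho^2)\Bigl(\frac{1-(1+\gamma/2)/q}{1-1/(q-2)}\Bigr)^{r-1}r\lambda_{q-2}m^{r-1}
  &\le e^{55\delta\rho^2-\gamma\rho/6}\,r\lambda_{q-2}m^{r-1}\\
  &\le(1-\gamma\rho/8)\,r\lambda_{q-2}m^{r-1}.
\end{align*}
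Here the fraction is at most $1-\gamma/(3q)$, and $r-1\ge r/2$. Summing over $m$ and using~\eqref{eq:dense}, we obtain for large $n$
\[
  t_r(H')>\lambda_{q-2}(h')^r+\frac{\gamma\rho}8\lambda_{q-2}\bigl(h^r-(h')^r\bigr).
\]
If all of $X$ was deleted, then $H'$ contains a $(q-1)$-clique by Lemma~\ref{lem:FR}. This clique is light, a contradiction. Otherwise $h-h'\ge\gamma h/(3q)$, so $h^r-(h')^r\ge\gamma\rho(h')^r/3$. Then
\[
  t_r(H')>(1+\gamma^2\rho^2/24)\lambda_{q-2}(h')^r .
\]
As $\delta\ll\gamma$, this contradicts~\eqref{eq:claim} with $T=V(H')$, $p=q-2$, and $j=r$. Hence the clique $K$ exists.

\textbf{Returning to the critical graph.}
In $G$, each $v\in S$ has at most $a(v)h\le\gamma h$ non-neighbors in $S$. Also,
\[
  \sum_{v\in K}a(v)\le\frac{q-1}q+\sum_{v\in K}\pi(v)\le1+2\gamma .
\]
Lemma~\ref{lem:omit} therefore applies. Since $2\sqrt\gamma=\eps/4$ and $h\ge(1-1/q)n$, it gives
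\[
  n-h\ge\Bigl(1-\frac\eps4\Bigr)\Bigl(1-\frac1q\Bigr)\frac n{q+1}>\Bigl(1-\frac\eps2\Bigr)\frac nq .
\]
This contradicts~\eqref{eq:few}. As $\eta>0$ was arbitrary, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:phase}]
We may assume that $\eps<0.1$. Write $\rho=r/q$, and let $k$ be large in terms of $\eps$.

Suppose first that $r\le(\rho_0-\eps)k$. Then $\rho\le\rho_0-\eps/2$, so $\Psi(\rho)\ge-1+2c$ for some $c\in(0,1/2)$ depending only on $\eps$. By~\eqref{eq:ratio}, $\lambda_{q-2}(r)\ge e^{-(1-c)\rho}\lambda_q(r)$. Theorem~\ref{thm:bounds}, with $c$ in place of $\eps$, now gives $g_{k,r}(n)=(\lambda_{q-2}(r)+o(1))n^r$. This is (i).

Suppose next that $r\ge(\rho_0+\eps)k$. By~\eqref{eq:ratio} when $\rho\le3/4$, and by~\eqref{eq:top} otherwise, there is $c'>0$ depending only on $\eps$ such that
\[
  \lambda_{q-2}(r)\le e^{-\rho-c'}\lambda_q(r)<(1-1/q)^r\lambda_q(r).
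\]
So the second term is the larger one in both parts of Theorem~\ref{thm:bounds}, and the formula in (i) fails. The lower bound in (ii) follows from $q^2/(q-1)<q+1+\eps$. The upper bound follows from Theorem~\ref{thm:bounds}(b), applied with $\eps/2$, because $qe^{(1-\eps/2)/q}>q+1-\eps$.
\end{proof}

\section*{Data availability}

No data or computer calculations are used in the proofs.

\end{document}
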